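\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tM}{\widetilde M}
\newcommand{\st}{\mathrm{st}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\Hom}{Hom}
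\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Forg}{Forg}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\at}{at}

\title[Stable cohomology of Bridgeland moduli spaces]{Stable Cohomology of Bridgeland Moduli Spaces on Gushel--Mukai Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be any smooth Gushel--Mukai threefold and let $v$ be any nonzero numerical class of its Kuznetsov component. We show that, in degrees up to a constant multiple of $\sqrt{-\chi(v,v)}$, the rational cohomology of the moduli space of stable objects of class $v$ is freely generated by tautological classes. This order of growth is optimal. We also compute, in such a range, the cohomology of every fibre of the Abel--Jacobi map. In particular, for all but finitely many $v$, the moduli space and all of its Abel--Jacobi fibres are integral and normal.
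\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
Let $X$ be a smooth complex Gushel--Mukai (GM) threefold with Mukai bundle $\cU$, and write
\[
\mathrm D^{\mathrm b}(X)=\langle \Ku(X),\cO_X,\cU^\vee\rangle .
\]
The Serre functor of $\Ku(X)$ is $\tau[2]$ for an involution $\tau$. The numerical Grothendieck group $\Lambda$ of $\Ku(X)$, with the form $(v,w)=-\chi(v,w)$, is the Euclidean lattice $\ZZ^2$ \cite{KP}. We put $|v|=\sqrt{v^2}$. Up to the action of $\widetilde{\mathrm{GL}}{}_2^+(\mathbb R)$, there is exactly one Serre-invariant stability condition $\sigma$ on $\Ku(X)$ \cite{BLMS,PR,JLLZ}. For $v\neq0$, let $\cM(v)$ be the stack of semistable objects of class $v$, let $M(v)$ be its proper good moduli space, and let $M^{\st}(v)$ be the stable locus. The space $M(v)$ is nonempty \cite{PPZ23}, and it equals $M^{\st}(v)$ when $v$ is primitive.

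Ma \cite{Ma} proved that $M(v)$ is irreducible if $v$ is primitive, $v^2$ is odd and $X$ is general. This is a computation of $H^0$. For vector bundles on a curve, irreducibility is the degree zero case of a much stronger statement: in a range of degrees growing with the rank, the cohomology is freely generated by tautological classes \cite{AB}, and there is a similar result with fixed determinant. We prove the corresponding statements for $\Ku(X)$, with no assumption on the parity or the divisibility of $v$, and for every $X$.

\subsection{Main results}
For families $\cE,\cF$ of objects of $\Ku(X)$ over a base $S$, with projection $p\colon S\times X\to S$, put $V(\cE,\cF)=Rp_*R\mathcal Hom(\cE,\cF)[1]$. For $j\geq1$, the \emph{tautological classes} of $\cE$ are
\[
\theta_j(w)=\ch_jV(W,\cE)\in H^{2j}(S,\QQ),\qquad
\psi_j(\gamma)=p_*\bigl(\ch_{j+1}(\cE)\,\gamma\bigr)\in H^{2j-1}(S,\QQ),
\]
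where $W$ is a fixed object of class $w\in\Lambda$ and $\gamma\in H^3(X,\QQ)\cong\QQ^{20}$. They are linear in $w$ and $\gamma$. Let $\bA$ be the free graded-commutative algebra on these symbols. It has two generators in each positive even degree and twenty in each odd degree. For families of class $v$, let $\bA_v\subset\bA$ be the subalgebra of polynomials that are unchanged when $\cE$ is twisted by a line bundle from the base. Then $\bA=\bA_v[z]$, where $z=\theta_1(v)/v^2$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. For every smooth GM threefold $X$, every nonzero $v\in\Lambda$ and every $k\leq c|v|-1$, the maps
\[
\bA^k\longrightarrow H^k(\cM(v),\QQ),\qquad \bA_v^k\longrightarrow H^k(M^{\st}(v),\QQ)
\]
are isomorphisms. Thus, in this range, the Betti numbers of $M^{\st}(v)$ are the coefficients of
\[
(1-t^2)\prod_{j\geq1}\frac{(1+t^{2j-1})^{20}}{(1-t^{2j})^2}=1+20t+191t^2+1180t^3+\cdots .
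\]
\end{theorem}

The order $|v|$ is optimal: for infinitely many $v$, the second map is not injective in degree $2|v|+2$ (Remark~\ref{rem:sharp}).

The analogue of the determinant is the Abel--Jacobi map $\AJ$. It takes values in the ten-dimensional intermediate Jacobian $J(X)$, and sends $E$ to the invariant of $c_2(E)-c_2(E_0)$ for a base point $E_0$. Irreducibility holds in each of its fibres.

\begin{theorem}\label{thm:AJ}
After decreasing $c$, the following holds for every smooth GM threefold $X$ and every $v$ with $|v|\geq1/c$.
\begin{enumerate}
\item $M(v)$ is an integral normal projective variety, and $\AJ\colon M(v)\to J(X)$ is flat and surjective. Every fibre is integral and normal, of dimension $v^2-9$.
\item For every $p\in J(X)$ and $k\leq c|v|-1$, the fibre of $M^{\st}(v)$ over $p$ satisfies
\[
H^k(M^{\st}(v)_p,\QQ)\cong\bigl(\bA_v/(\psi_1(\gamma):\gamma\in H^3(X,\QQ))\bigr)^k .
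\]
\end{enumerate}
\end{theorem}

We do not compute $c$, and the theorems say nothing about the finitely many classes with $|v|<1/c$. For primitive classes we expect a range of order $v^2$, but we do not prove this.

\subsection{Strategy of the proof}
Up to degree about $|v|/4$, the cohomology does not change if we remove the singular locus of $\cM(v)$, or if we add the objects whose Harder--Narasimhan phases lie in a short interval. So we can use both the Hodge theory of a smooth variety and direct sum maps. We work on a very general $X$ and deform at the end. There are three steps.

First, we show that the tautological classes are independent. We test them on extensions of objects coming from a K3 surface by many small objects. If the primitive part of $v$ is long, this works up to a degree much larger than $|v|$.

Second, a Chern class computes the sum or the difference of the diagonal and the graph of $\tau$, according to the parity of $v^2$. As a result, every class of low degree is annihilated by an odd generator, up to a tautological correction. For $v^2$ odd, the hard Lefschetz theorem shows that such annihilated classes vanish.

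Third, for $v^2$ even this argument gives nothing, even in degree zero. We restrict a hypothetical extra class to direct sums as far as possible. By elementary modifications we then move it to a moduli space of odd square. There it produces a relation whose degree is linear in the length of the numerical class, and the first step excludes this.

\subsection{Related work}
The closest result is \cite{Ma}, from which we also take the Hodge index bound for $\tau$-fixed objects. Perry, Pertusi and Zhao \cite{PPZ23} developed the relation with the K3 cover. They asked about the components of $M(v)$ and its map to $J(X)$. For cubic threefolds, Li, Lin, Pertusi and Zhao \cite{LLPZ} proved irreducibility and studied the general Abel--Jacobi fibre. Our use of extensions of stable objects is close to theirs.

The diagonal argument goes back to Mukai, Ellingsrud--Str{\o}mme and Beauville. We use it in the spirit of \cite{Mar,KLS,Ma}. The filtration in Lemma~\ref{lem:codim} is modelled on \cite{CB}. Stabilization of Betti numbers for sheaves on surfaces was conjectured by Coskun and Woolf \cite{CW}. Projectivity of $M(v)$ for general $X$ is due to \cite{FGLZ}; see \cite{MY} for recent projectivity results in another setting.

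\subsection{Organization of the paper}
Section~2 collects facts on $\Ku(X)$, and Section~3 treats codimensions, projectivity and the diagonal. Independence is proved in Section~4 and generation in Section~5. Section~6 passes to arbitrary $X$ and proves Theorem~\ref{thm:AJ}.

\subsection*{Conventions}
Cohomology has rational coefficients unless stated otherwise. A class $v$ is \emph{odd} or \emph{even} according to the parity of $v^2$; parity is additive. We write $v_0$ for the primitive class on the ray of $v$, and $d_v=v^2+1$. The constants $c_i>0$ do not depend on $v$. Since we may decrease them, we may always assume that $|v|$ is large when proving a statement in a range such as $k+1\leq c_i|v|$.

\section{Kuznetsov components and stability conditions}

\subsection{The Enriques structure}
We normalize $\sigma=(Z,\cP)$ so that $Z\colon\Lambda_{\mathbb R}\to\mathbb C$ is an isometry, and we denote phases by $\phi$. The involution $\tau$ preserves classes and phases, and $\Ext^2(E,F)=\Hom(F,\tau E)^\vee$. Let $\cM^\circ(v)$ and $M^\circ(v)$ be the loci of stable objects with $E\not\cong\tau E$. These objects are unobstructed. So $M^\circ(v)$ is smooth of dimension $d_v$, and it is smooth over the base when $X$ moves in a family.

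Let $\cD=\Ku(X)^{\ZZ/2}$ be the K3 cover, with the adjoint functors $\Forg$ and $\Inf$ and the induced stability condition $\omega$. On $\Lambda$ one has $\Forg\circ\Inf=2$. We use the following facts.
\begin{enumerate}
\item[(a)] $\cD$ is the Kuznetsov component of a GM fourfold or, for special $X$, the derived category of a K3 surface. The stability condition $\omega$ lies in the distinguished component \cite[\S\S7--8]{PPZ23}.
\item[(b)] Let $E$ be stable. If $E\not\cong\tau E$, then $\Inf E$ is stable. Otherwise $E=\Forg F$ with $F$ stable and $[F]^2\leq[E]^2/2$; see \cite[\S5]{PPZ23} and \cite[Lemma~4.4 and the proof of Lemma~4.7]{Ma}.
\item[(c)] For very general $X$, the numerical Grothendieck group of $\cD$ is $\Inf\Lambda$ \cite[\S7]{PPZ23}. Hence $M^\circ(v)=M^{\st}(v)$ for $v\notin2\Lambda$.
\item[(d)] Every primitive class lies in the image of $\Forg$ for some special GM threefold \cite[Lemmas~7.7--7.9]{PPZ23}.
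\item[(e)] For primitive $v$, the moduli space $M(v)$ is fine \cite[\S5]{Ma}.
\end{enumerate}

Dualizing and then mutating to the left through $\cO_X$ gives an anti-autoequivalence of $\Ku(X)$, because $\cU(1)=\cU^\vee$. By the uniqueness of $\sigma$, it preserves stability and reverses the order of phases. It acts on $\Lambda$ by a reflection. We refer to this symmetry as \emph{duality}.

A \emph{sector} is an interval $I$ of phases of length at most $1/3$, possibly a point. We write $w\in I$ if $w\in\Lambda$ is nonzero and has phase in $I$. Let $\ell(I)$ be the least length of such a $w$. For $v\in I$, let $\cM_I(v)$ be the stack of objects of $\cP(I)$ of class $v$. Only finitely many Harder--Narasimhan types occur, so it is an open substack of finite type in the stack of objects \cite{BLMNPS}. An \emph{octant} is the closed sector spanned by classes $e,e'$ with $e^2=(e,e')=1$ and $e'^2=2$.

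\subsection{Tautological classes}
The generators $\theta_j,\psi_j$ are additive in exact triangles, and they vanish on constant families. Duality preserves them up to signs and its reflection of $\Lambda$. By Grothendieck--Riemann--Roch and the definition of $\Ku(X)$, the class $\ch(\cE)$ lies in $H^*(S)\otimes(\ch(\Lambda_\QQ)\oplus H^3(X))$. Thus its K\"unneth components of positive degree are the generators. It follows that the Chern classes of $V(\cE,\cF)$ are given by elements of $\bA\otimes\bA$ that depend only on the numerical classes.

Replacing $\ch(\cE)$ by $\ch(\cE)e^{-z}$ gives the \emph{normalized} generators. The normalization of $\theta_1(v)$ is zero, and the others freely generate $\bA_v$. The stable stack is a $\mathbb G_m$-gerbe, with cohomology $H^*(M^{\st}(v))[z]$, and $\bA_v$ maps to $H^*(M^{\st}(v))$. The Bayer--Macr\`i class on $M(v)$ is a positive multiple of $h=\theta_1(w)$, for a suitable nonzero $w$ orthogonal to $v$.

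Since $\tau$ acts trivially on $\Lambda$, it fixes $\theta_j$. Moreover, $\tau E$ is the projection of $E(1)[-1]$ to $\Ku(X)$. Twisting and projecting do not change the $H^3(X)$-component of the Chern character. Therefore
\begin{equation}\label{eq:tau}
\tau^*\theta_j=\theta_j,\qquad \tau^*\psi_j=-\psi_j .
\end{equation}

\subsection{Elementary modifications}\label{ss:hecke}
Let $(a,a^*)$ be a basis of $\Lambda$ with $\phi(a)-1<\phi(a^*)<\phi(a)$, and work in the heart $\cP(\phi(a)-1,\phi(a)]$. An object of class $xa+ya^*$ has $y\geq0$ and slope $\mu=x/y$. It lies in $\cP[\phi(a^*),\phi(a)]$ exactly when all its quotients have $x\geq0$. We then call it \emph{nonnegative}.

Fix a stable object $A$ of class $a$; it is simple in this heart. Let $u=x_ua+y_ua^*$ with $x_u\geq0$ and $y_u>0$, and put $b=u+a$. A quotient $Q$ of a semistable object of class $u$ is \emph{critical} if $0<y(Q)<y_u$ and $\mu(Q)\leq\mu(b)$.

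\begin{lemma}\label{lem:hecke}
Let $G$ be semistable of class $u$.
\begin{enumerate}
\item If $E$ is semistable of finite positive slope, the kernel of a nonzero map $E\to A$ is nonnegative.
\item A critical quotient of $G$ and its kernel are nonnegative.
\item If $G$ has no critical quotient, every nonsplit extension $0\to G\to B\to A\to0$ is stable.
\item If $G=\bigoplus G_i$ with $G_i$ pairwise nonisomorphic and stable of slope $0$, and the extension class is nonzero in each $\Ext^1(A,G_i)$, then $B$ is stable.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A quotient $Q'$ of the kernel gives a quotient of $E$ of class $[Q']+a$. So $x(Q')+1>0$.

(2) The quotient $Q$ is nonnegative because $G$ is. A quotient $Q'$ of the kernel gives a quotient of $G$ of class $[Q]+[Q']$. So $x(Q')\geq(\mu(u)-\mu(b))y(Q)=-y(Q)/y_u>-1$.

(3) and (4). If $B$ is not stable, it has a proper stable quotient $C$ with $\mu(C)\leq\mu(b)$. If $y(C)=y_u$, the kernel of $B\to C$ has $y=0$. It then meets $G$ trivially and splits the extension. So $y(C)<y_u$, and the image $Q$ of $G$ in $C$ is critical. This proves (3). In case (4) we get $0\leq x(Q)\leq x(C)<1$, so $Q=C$ has slope $0$. Then $G\to C$ is the projection to some $G_i$, and $B\to C$ splits the $i$-th component of the extension.
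\end{proof}

Let $\cG$ and $\cA$ be families of semistable objects of classes $u$ and $a$ over a smooth quasi-projective $S$. Then $V(\cA,\cG)$ is a complex of vector bundles $K^0\to K^1$, of rank $r=(a,u)$. The space $\pi\colon\PP=\PP\Ext^1(\cA,\cG)\to S$ of nonzero extensions up to scale is the zero locus of a section of $K^1(1)$ on $\PP(K^0)$. Let $[\PP]^{\vir}$ be the localized top Chern class of this section, and let $\zeta=c_1(\cO(1))$. The projective bundle formula gives
\begin{equation}\label{eq:segre}
\pi_*\bigl(\zeta^{r-1+i}\cap[\PP]^{\vir}\bigr)=s_i,\qquad\text{where }\ \sum_i s_i=c\bigl(V(\cA,\cG)\bigr)^{-1}.
\end{equation}

\section{Geometry of the moduli spaces}

\subsection{Codimension estimates}

\begin{lemma}\label{lem:codim}
Let $v\in I$ and $|v|\geq2$. Then $\cM_I(v)$ is a local complete intersection of pure dimension $v^2$, in which the complement of $\cM^\circ(v)$ has codimension at least $\ell(I)|v|/4$. The complement of $M^\circ(v)$ in $M(v)$ has codimension at least $|v_0||v|/4$.
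\end{lemma}

\begin{proof}
By (b), the $\tau$-fixed locus in $M^{\st}(w)$ has dimension at most $w^2/2+2$. Hence $\dim M^{\st}(w)\leq w^2+1$ for all $w$. For $w=v$, this locus has dimension at most $d_v-v^2/4$.

Let $E$ be strictly semistable. Choose a filtration in which $E_i/E_{i-1}=S_i^{\oplus m_i}$ is the largest such subobject of $E/E_{i-1}$, where $S_i$ is stable of class $w_i$ and has the phase of $E$. Whenever $\Hom(\tau S_i,E/E_i)\neq0$, take $S_{i+1}=\tau S_i$ and call $i$ and $i+1$ linked. Then $\Ext^2(E/E_i,S_i^{\oplus m_i})$ has dimension $m_im_{i+1}$ in the linked case, and it vanishes otherwise.

We count parameters for these filtered objects. The Euler characteristics of the extensions contribute $\sum_{i<j}m_im_j(w_i,w_j)$. In addition, a maximal chain of linked indices, with common class $w$, contributes at most
\[
(w^2+1)-\sum m_i^2+\sum m_im_{i+1}\leq w^2 .
\]
The dimension is therefore smaller than $v^2$ by at least
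\[
\sum_i(m_i^2-1)w_i^2+\sum_{i<j}m_im_j(w_i,w_j)\geq|v_0||v|/2 .
\]
This count applies to every class, so $\dim\cM(w)\leq w^2$ for all $w$.

If $E_i,E_j$ are semistable and $\phi(E_i)>\phi(E_j)$, then $\Ext^2(E_j,E_i)=0$. So an unstable Harder--Narasimhan stratum of type $(v_i)$ has dimension at most $v^2-\sum_{i<j}(v_i,v_j)$. In a sector we have $(v_i,v_j)\geq|v_i||v_j|/2$. Keeping only the terms that involve the shortest $v_i$, we see that the sum is at least $\ell(I)|v|/4$.

Objects of $\cP(I)$ have self-extensions only in degrees $0,1,2$. Thus $\cM_I(v)$ is locally cut out in a smooth stack with expected dimension $v^2$, and the first assertion follows. Finally, the strictly semistable locus of $M(v)$ is covered by products $M(v_1)\times M(v_2)$. By induction, these have dimension at most $v^2+2-2|v_1||v_2|\leq d_v+1-|v_0||v|$.
\end{proof}

On a local complete intersection, a local system shifted by the dimension is perverse. Its cohomology with support in a closed subset therefore vanishes in degrees below the codimension. For every open $\cM'$ with $\cM^\circ(v)\subset\cM'\subset\cM_I(v)$, we get
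\begin{equation}\label{eq:depth}
H^k(\cM_I(v))\xrightarrow{\ \sim\ }H^k(\cM')\qquad\text{for }k\leq\ell(I)|v|/4-2,
\end{equation}
and likewise with coefficients in a local system. We use these identifications freely.

\subsection{Projectivity and linear sections}

\begin{lemma}\label{lem:ample}
If $v^2\neq4$ and $M^\circ(v)$ is dense in $M(v)$, then $h$ is ample. In particular, $h$ is ample whenever $v^2>4$.
\end{lemma}

\begin{proof}
Put $\lambda=\Inf v$; it is not of O'Grady's ten-dimensional type. For a $\lambda$-generic $\omega'$ near $\omega$, the space $M_{\omega'}(\lambda)$ is a projective irreducible symplectic variety with second cohomology $\lambda^\perp$. See \cite{BM,PPZ22} for primitive $\lambda$, and \cite{Sac}, including its last section on GM varieties, for the other cases.

The Bayer--Macr\`i class $\ell_\omega$ is strictly nef on $M_\omega(\lambda)$ \cite[Theorem~21.25]{BLMNPS}. Its pullback to $M_{\omega'}(\lambda)$ is nef with positive Beauville--Bogomolov square. So the pullback is big, and it is semiample by the base point free theorem. Therefore $\ell_\omega$ is ample on the image $N$ of $M_{\omega'}(\lambda)$ in $M_\omega(\lambda)$. This image is closed and contains the stable locus. By (b), the finite map $\Inf\colon M(v)\to M_\omega(\lambda)$ lands in $N$, and it pulls $\ell_\omega$ back to a positive multiple of $h$.
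\end{proof}

For the rest of this section let $v^2>4$. A \emph{linear section} is a general complete intersection $Y\subset M(v)$, of dimension $m<|v_0||v|/4$, of divisors in a $\tau$-invariant very ample system whose class is a multiple of $h$. By Lemma~\ref{lem:codim}, $Y$ is smooth and lies in $M^\circ(v)$. The Lefschetz theorem for quasi-projective manifolds \cite{GM} gives
\begin{equation}\label{eq:lef}
H^k(M^\circ(v))\xrightarrow{\ \sim\ }H^k(Y)\qquad\text{for }k<m,
\end{equation}
also with local coefficients. In particular, these groups are pure. By hard Lefschetz, for each nonzero $\alpha\in H^k(M^\circ(v))$ there is $\alpha'\in H^k(M^\circ(v))$ with
\begin{equation}\label{eq:HL}
\int_Y\alpha\,\alpha'\,h^{m-k}\neq0 .
\end{equation}

We also fix a smooth projective $\tM$, possibly disconnected, with a map $f\colon\tM\to\cM(v)$ such that $\tM\to M(v)$ is generically finite, of the same positive degree $\delta$ over each component. To construct it, apply the reduction of stabilizers \cite[Theorem~2.11]{ER} to the $\mathbb G_m$-rigidification of $\cM(v)$. This gives a proper Deligne--Mumford stack. Then take an alteration on which the gerbe becomes trivial, and repeat components to make the degrees equal.

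\subsection{The diagonal}

\begin{lemma}\label{lem:diag}
Put $d=d_v$.
\begin{enumerate}
\item If $\alpha\in H^k(M^\circ(v))$ has weight $k$ and $\tau^*\alpha=(-1)^d\alpha$, then $\alpha$ comes from $\bA_v$.
\item Let $v$ be odd. Suppose that $y\in H_{2j}(M^\circ(v))$ pairs nontrivially with some $P\in\bA_v$. Then there is a nonzero $R\in\bA^{2d-2j}$ whose image in $H^*(\cM^\circ(v))$ is the Poincar\'e dual of $y+\tau_*y$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\cM^\circ(v)\times\cM(v)$ consider $V=V(\cE_1,\cE_2)$ and the loci $\Delta=\{E_2\cong E_1\}$ and $\Gamma=\{E_2\cong\tau E_1\}$. They are closed and disjoint, lie in the smooth locus, and have codimension $d$. Away from them, $V$ is a vector bundle of rank $d-1$. So $c_d(V)$ is a sum of local contributions along $\Delta$ and $\Gamma$.

Near a point of $\Delta$, the complex $V$ has the form $\cO\xrightarrow{s}\cO^d$ in degrees $-1,0$. The normal derivative of $s$ is the Kodaira--Spencer isomorphism, so the multiplicity is $1$. Serre duality gives $V^\vee=V(\cE_2,\tau\cE_1)$, so the multiplicity along $\Gamma$ is $(-1)^d$. Thus
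\[
c_d(V)=[\Delta]+(-1)^d[\Gamma],
\]
and the left side is given by an element of $\bA\otimes\bA$.

For (1), the pullback of $\alpha$ extends to a class $\tilde\alpha$ on $\tM$, because it has weight $k$ \cite{Del}. Integrating $c_d(V)\tilde\alpha$ over $\tM$ gives a tautological class on $\cM^\circ(v)$, equal to $2\delta\alpha$. Now take its constant term in $z$.

For (2), lift $y$ to $\cM^\circ(v)$ and evaluate the first tensor factor of $c_d(V)$ on it. We obtain $R\in\bA$. Its image on $\cM(v)$ is the pullback of the compactly supported class on $M^\circ(v)$ dual to $y+\tau_*y$. We may assume that $P$ has degree $2j$, so it is $\tau$-invariant by \eqref{eq:tau}. Then $\int_{\tM}RP=2\delta\langle P,y\rangle\neq0$, and hence $R\neq0$.
\end{proof}

\section{Independence of the tautological classes}

In this section and the next, we fix one very general $X$. We treat the classes $\psi_1$ and the even generators separately, and then combine them.

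\subsection{Classes of degree one}

\begin{lemma}\label{lem:H1}
If $e^2=1$, the Abel--Jacobi map $H_1(M(e),\ZZ)\to H_3(X,\ZZ)$ is surjective. For every primitive $w$, the map $\psi_1\colon H^3(X)\to H^1(M(w))$ is injective.
\end{lemma}

\begin{proof}
The space $M(e)$ is the minimal model of the surface of conics on $X$ or on a line transform of $X$, and it has $K^2=720$ \cite{JLLZ,DIM}. Its tangent bundle has class $\cO+V(\cE,\cE)$. In the Riemann--Roch formula for $c_1$, the even K\"unneth components cancel because $\chi$ is symmetric. The odd ones give $K=\pm2\sum_i\psi_1(\gamma_i)\psi_1(\gamma_i')$, where $(\gamma_i,\gamma_i')$ is an integral symplectic basis.

The threefold $X$ is a quadric section of the quintic del Pezzo fourfold, which has $H_3=0$. So the unimodular lattice $H_3(X,\ZZ)$ is generated by one orbit of vanishing cycles. By the Picard--Lefschetz formula, each monodromy invariant subgroup has the form $nH_3(X,\ZZ)$ with $n\geq0$. For the image of $H_1(M(e),\ZZ)$, the formula for $K$ shows that $720$ is a multiple of $4n^4$. Hence $n=1$.

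A primitive $w$ with $w^2>1$ is the sum of a basis $(a,a^*)$ of shorter vectors with $r=(a,a^*)\geq0$. Here $r=0$ only if both have length one. By Lemma~\ref{lem:hecke}(3), the space $\PP\Ext^1(A,\cG)$ over $M(a^*)$ maps to $M(w)$. Suppose that $\psi_1(\gamma)$ vanishes on $M(w)$. If $r>0$, then \eqref{eq:segre} shows that it vanishes on $M(a^*)$. If $r=0$, then $s_1=\pm h$, and \eqref{eq:segre} gives $h\psi_1(\gamma)=0$ on the surface $M(a^*)$. In both cases $\gamma=0$, by induction and hard Lefschetz.
\end{proof}

\subsection{The even generators}
For $P\in\bA$, let $\overline P$ be the polynomial obtained by setting all odd generators equal to zero.

\begin{lemma}\label{lem:even}
There is $c_0$ such that if $P\in\bA^k$ vanishes on $\cM^\circ(v)$ and $k+1\leq c_0|v_0||v|$, then $\overline P=0$.
\end{lemma}

\begin{proof}
Fix primitive representatives $v_1$ of the three nonzero elements of $\Lambda/2\Lambda$. For each of them, use (d) to fix a special $X_0$ and a class $\lambda_1$ with $\Forg\lambda_1=v_1$. The class $\eta=2\lambda_1-\Inf v_1$ is orthogonal to $\Inf\Lambda$. It is nonzero, since $\lambda_1^2$ is even and $4\nmid v_1^2$.

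Write $v=iv_1+2w$ with $i\in\{1,2\}$, and put
\[
\lambda=i\lambda_1+\Inf w=\tfrac12(\Inf v+i\eta).
\]
Then $\Forg\lambda=v$ and $\lambda^2=v^2/2+O(1)$. Write $\lambda=q\lambda'$ with $\lambda'$ primitive. The integer $q$ divides $2\lambda-\Inf\Forg\lambda=i\eta$, so it is bounded.

Let $\mathcal N$ be the stack of $\omega'$-stable objects of class $\lambda'$, for a generic $\omega'$ near $\omega$. It is a $\mathbb G_m$-gerbe over a manifold of $K3^{[n]}$-type \cite{BM}, where $2n=\lambda'^2+2$ is at least a fixed positive multiple of $v^2$. Its cohomology is even, and is generated by the K\"unneth components of the universal Chern character \cite{Mar,MZ}. There are $24$ of these in each positive even degree. By G\"ottsche's formula \cite{Got}, they satisfy no relation in degrees at most $n$. Under the map $F\mapsto\Forg(F)^{\oplus q}$, the odd generators of $\bA$ pull back to zero. By adjunction and the injectivity of $\Inf$, the even generators pull back to linearly independent K\"unneth components. So it suffices to show that $P$ vanishes on the stack $\cM(v)$ of $X_0$.

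The moduli stack of GM threefolds is irreducible \cite{KP}, and the stacks $\cM(v)$ exist in families \cite{BLMNPS}. Over a dense open subset, the kernels of the maps $\bA^k\to H^k(\cM^\circ(v))$ form a local system. Parallel transport does not change $\overline P$. We may therefore assume that $P$ is a relation on threefolds arbitrarily close to $X_0$. The family of spaces $M^\circ(v)$ is smooth, so every compact cycle in the fibre over $X_0$ extends to nearby fibres. Hence $P$ vanishes on $\cM^\circ(v)$ for $X_0$, and then on $\cM(v)$ by \eqref{eq:depth}.
\end{proof}

\subsection{All generators}
Give the variable $s_j$ weight $j$ and each $\zeta_i$ weight $1$, and put $s_0=1$. Define a $\QQ[s_1,s_2,\dots]$-linear map by $\langle\zeta_1^{j_1}\cdots\zeta_n^{j_n}\rangle=s_{j_1}\cdots s_{j_n}$.

\begin{lemma}\label{lem:moments}
If $0\neq P\in\QQ[s_1,s_2,\dots][\zeta_1,\dots,\zeta_n]$ has weight at most $D$, then there are integers $0\leq e_i\leq\sqrt{2D}$ with $\langle P\zeta_1^{e_1}\cdots\zeta_n^{e_n}\rangle\neq0$.
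\end{lemma}

\begin{proof}
Given positive rational numbers $q_1,\dots,q_m$ with sum $1$ and a map $\nu\colon\{1,\dots,n\}\to\{1,\dots,m\}$, substitute $s_j=\sum_lq_lt_l^j$ and $\zeta_i=t_{\nu(i)}$ in $P$. Call the result $P_\nu(t)$. For large $m$ some $P_\nu$ is nonzero, because power sums are algebraically independent. Choose the data with $P_\nu\neq0$ and $m$ minimal. Then $P_\nu$ vanishes whenever two of the $t_l$ agree, so $\binom m2\leq D$.

The same substitution turns $\langle P\prod\zeta_i^{e_i}\rangle$ into
\[
\sum_\nu P_\nu(t)\prod_iq_{\nu(i)}t_{\nu(i)}^{e_i}.
\]
A tensor power of the Vandermonde matrix is invertible. So this sum is nonzero for some exponents $e_i\leq m-1\leq\sqrt{2D}$.
\end{proof}

Put
\[
L(v)=\min(|v_0|,|v|^{1/3}),\qquad \rho(v)=L(v)\,|v|\ \geq\ |v| .
\]

\begin{proposition}\label{prop:free}
There is $c_1$ such that $\bA^k\to H^k(\cM^\circ(v))$ is injective for $k+1\leq c_1\rho(v)$.
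\end{proposition}

\begin{proof}
Let $0\neq R\in\bA^k$ be a relation. Let $n$ be the number of odd factors in one of its monomials. There are twenty odd generators in each odd degree, so $n\leq\sqrt{20k}$.

\emph{Step 1: the sector.} Write $L=L(v)$. Start with the basis $(p,q)$ of an octant containing $v$. As long as $v$ is interior to the cone and $|p+q|\leq L$, subdivide the cone by $p+q$ and keep a half containing $v$. The process ends in one of two ways.
\begin{enumerate}
\item[(i)] The class $v$ lies on a boundary ray. Let $I$ be this ray and put $a=v_0$.
\item[(ii)] We have $v=xp+yq$ with $x,y>0$, and $|p+q|>L$. Let $I$ be the open cone. We may assume $x|p|\geq|v|/2$, and we put $a=p$. By duality we may also assume $\phi(a)>\phi(v)$.
\end{enumerate}
In both cases $\ell(I)\geq L$ and $|a|\leq2L$. For small $c_1$, the relation $R$ holds on $\cM_I(v)$ by \eqref{eq:depth}. Since $L^3\leq|v|$, we also have $n|a|\leq|v|/4$. Hence $v'=v-na$ lies in $I$, with $|v'|\geq3|v|/4$ and $|v'_0|\geq L$. For small $c_1$, Lemma~\ref{lem:even} applies to $v'$ up to degree $10k$.

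\emph{Step 2: the test classes.} Choose a smooth quasi-projective $S$ with a family $\cF$ such that $H^*(\cM^\circ(v'))\to H^*(S)$ is injective up to degree $10k$. For example, take an alteration of $M^\circ(v')$ times a large projective space, and twist the family by $\cO(1)$. By Lemma~\ref{lem:H1}, there are pairwise disjoint smooth affine curves $C_1,\dots,C_n\subset M(a)$, possibly disconnected, on which $\psi_1$ is injective. They are obtained by removing finite sets from general complete intersection curves. Let $\cA_i$ be the family over $C_i$.

Evaluate $R$ on the class $\cF+\sum_i\cA_i\otimes\cO(-\zeta_i)$, where the $\zeta_i$ are variables. Integrate over a $1$-cycle in each $C_i$, and set the odd generators of $\cF$ equal to zero. The result is a polynomial $P$ in the $\zeta_i$ and the even generators.

Only the monomials of $R$ with exactly $n$ odd factors contribute to $P$. In them, each even generator is translated by a polynomial in the $\zeta_i$, which is an invertible substitution. Each $\psi_j(\gamma)$ becomes
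\[
\sum_i\psi_1(\gamma)|_{C_i}\,\frac{(-\zeta_i)^{j-1}}{(j-1)!}.
\]
On $n$-fold products, this is the inclusion of the $n$-th exterior power of $H^3(X)\otimes\QQ[\zeta]$ in the $n$-th tensor power. So we can choose the cycles with $P\neq0$.

\emph{Step 3: the test family.} In case (i), the direct sums $F\oplus\bigoplus A_i$ lie in $\cM_I(v)$. So each coefficient of $P$ has the form $\overline Q$ for a relation $Q$ on $\cM^\circ(v')$. This contradicts Lemma~\ref{lem:even}.

In case (ii), consider the extensions $0\to F\to B\to\bigoplus A_i\to0$ all of whose components are nonzero. The phases of $B$ lie in $[\phi(v'),\phi(a)]$. The $A_i$ are pairwise nonisomorphic, so a stable subobject of $B$ of phase $\phi(a)$ would split one component. Thus $B\in\cP(I)$. It follows that $R$ vanishes on the fibre product of the spaces $\PP\Ext^1(\cA_i,\cF)$ over $S\times\prod C_i$.

Multiply this relation by $\prod\zeta_i^{r-1+e_i}$, where $r=(a,v')>0$. Push it forward by \eqref{eq:segre} and integrate over the chosen cycles. We obtain a relation $Q$ on $\cM^\circ(v')$ with
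\[
\overline Q=\Bigl\langle P\prod\zeta_i^{e_i}\Bigr\rangle .
\]
Here the $s_j$ are the Segre polynomials in the $\theta_j(a)$, and they can replace the $\theta_j(a)$ as free generators. Specialize the remaining even generators to numbers that keep $P$ nonzero, and apply Lemma~\ref{lem:moments}. We get $\overline Q\neq0$ for some $e_i\leq\sqrt k$. Then $\deg Q\leq k+2n\sqrt k\leq10k$, which again contradicts Lemma~\ref{lem:even}.
\end{proof}

\section{Generation by the tautological classes}

\subsection{Classes of odd square}
Decrease $c_1$ so that \eqref{eq:lef} holds in the range of Proposition~\ref{prop:free}. In this range, the $(-1)^{d_v}$-eigenspace of $\tau$ on $H^k(\cM^\circ(v))$ is tautological by Lemma~\ref{lem:diag}(1). By \eqref{eq:tau}, multiplication by an odd generator exchanges the two eigenspaces.

\begin{lemma}\label{lem:division}
Let $\alpha\in H^k(\cM^\circ(v))$, and let $\psi$ be a nonzero odd generator, normalized or not. If $k+2\deg\psi+1\leq c_1\rho(v)$, then $\psi(\alpha-Q)=0$ for some $Q\in\bA^k$.
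\end{lemma}

\begin{proof}
We may subtract the component of $\alpha$ in the $(-1)^{d_v}$-eigenspace. Then $\psi\alpha$ is the image of some $P\in\bA$. Since $\psi^2=0$, Proposition~\ref{prop:free} gives $\psi P=0$ in $\bA$. So $P=\psi Q$.
\end{proof}

\begin{proposition}\label{prop:odd}
If $v$ is odd and $5k+3\leq c_1\rho(v)$, then $\bA_v^k\to H^k(M^\circ(v))$ is bijective.
\end{proposition}

\begin{proof}
Let $\alpha\in H^k(M^\circ(v))$, and let $\psi$ be a normalized generator of degree $2k+1$. By Lemma~\ref{lem:division}, we may subtract an element of $\bA_v$ and assume $\psi\alpha=0$. Suppose $\alpha\neq0$, and choose $\alpha'$ as in \eqref{eq:HL}. The class $h$ and the homology class of $Y$ are $\tau$-invariant, so $R=\alpha\alpha'+\tau^*(\alpha\alpha')$ is nonzero. It is tautological because $d_v$ is even, and $\psi R=0$. By Proposition~\ref{prop:free}, $\psi$ divides $R$. This is impossible since $\deg R<\deg\psi$.
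\end{proof}

\subsection{Cuspidal classes}
Let $I$ be an octant. Call $\alpha\in H^*(\cM_I(u))$ \emph{cuspidal} if it pulls back to zero under every direct sum map
\[
\cM_I(u_1)\times\cM_I(u_2)\longrightarrow\cM_I(u),\qquad u_1,u_2\in I .
\]
The cuspidal classes form a $\tau$-stable ideal.

\begin{proposition}\label{prop:cusp}
There are $\epsilon>0$ and $r_0$ such that, for $|u|\geq r_0$, there is no nonzero cuspidal class of degree $k\leq\epsilon|u|$.
\end{proposition}

\begin{proof}
Take $\epsilon=\min(c_1,1)/20$, and let $|u|$ be large.

\emph{Step 1: reductions.} One of the two generators $e$ of the octant satisfies $u-e\in I$. Restricting to $\{E\}\times\cM(u-e)$ and using Proposition~\ref{prop:free}, we see that a cuspidal tautological class of degree at most $2\epsilon|u|$ vanishes. By Proposition~\ref{prop:odd}, this settles the case of odd $u$.

Let $u$ be even, and let $\alpha\neq0$ be cuspidal of degree $k$. The action of $B\mathbb G_m$ commutes with direct sums, and it induces $\partial/\partial z$ on $H^*(M^\circ(u))[z]$. So we may assume that $\alpha$ comes from $M^\circ(u)$ and is an eigenvector of $\tau$. It is not tautological. Hence its product with an odd generator of degree at most $\epsilon|u|$ is tautological and cuspidal. Therefore
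\begin{equation}\label{eq:killed}
\psi_j(\gamma)\,\alpha=0\qquad\text{for all $\gamma$ and }2j-1\leq\epsilon|u| .
\end{equation}

\emph{Step 2: choice of a basis.} Put $C=7/c_1$. We claim that there is a basis $(a,a^*)$ of $\Lambda$ in $I$, taken from a fixed finite set, with the following properties: $a$ is odd, $u\in\ZZ_{\geq0}a+\ZZ_{>0}a^*$, and $b=u+a$ satisfies
\begin{equation}\label{eq:long}
L(b)\geq CN,\qquad\text{where }N=\max(|a|,|a^*|).
\end{equation}
Let $e,e'$ span $I$, with $e^2=1$. First try $(a_1,a_1^*)=(e,e')$, or $(e+e',e)$ if $u$ is a multiple of $e$. If \eqref{eq:long} fails, then $u+a_1=ma$, where $a$ is primitive and odd, $|a|<3C$, and $a$ is interior to the cone of $(a_1,a_1^*)$. Write $a$ as the sum of a basis contained in that cone, and let $a^*$ be the summand on the side of $a_1^*$. Then $-a_1=xa+ya^*$ with $x,y$ bounded and $y>0$. As $m$ is large, $u=(m+x)a+ya^*$ has the required form. The divisibility of $u+a$ is at most $y$, so \eqref{eq:long} now holds.

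By duality we may assume $\phi(a)>\phi(a^*)$. We use the notation of \S\ref{ss:hecke}.

\emph{Step 3: compact support.} Let $\cG$ be the family of class $u$ on $\tM$. Let $W\subset\tM$ be the set of points where $G$ has a critical quotient or, in the case $x_u>0$, a nonzero map to $A$. It is the image of finitely many proper Quot spaces \cite[\S11 and Lemma~21.21]{BLMNPS} and, in that case, of $\PP\Hom(\cG,A)$.

By Lemma~\ref{lem:hecke}(1) and (2), over each of these spaces $\cG$ is an extension of two families of nonzero objects of $\cP(I)$. Scaling the extension class gives a homotopy in $\cM_I(u)$ to their direct sum. So $\alpha$ pulls back to zero on these spaces. A class on a smooth variety that vanishes on a smooth proper cover of a proper subvariety vanishes on that subvariety \cite[8.2.7]{Del}. Hence $f^*\alpha|_W=0$.

Choose $\alpha'$ as in \eqref{eq:HL}, and put $U=\tM\setminus W$. Then $f^*(\alpha\alpha')$ lifts to a class $\kappa\in H_c^{2k}(U)$, and
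\begin{equation}\label{eq:kappa}
\int_U\kappa\,h_u^{d_u-k}\neq0,
\end{equation}
where $h_u\in\bA^2$ is the class $h$ belonging to $u$.

\emph{Step 4: a cycle on $M^\circ(b)$.} Let $\pi\colon\PP=\PP\Ext^1(A,\cG)\to U$, with universal extension $\cG\otimes\cO(1)\to\cB\to A$. The class $b$ is odd. So Lemma~\ref{lem:hecke}(3) and (c) give a map $g\colon\PP\to\cM^\circ(b)$. The tautological classes of $\cB$ are those of $\cG\otimes\cO(1)$.

Write $\bA=\bA_b[z]$ and $r=(a,u)$. The class $g^*z$ has nonzero degree on the fibres of $\pi$, and $g^*h_u=\pi^*h_u$. By \eqref{eq:segre} and \eqref{eq:kappa}, the compact cycle $\eta=\pi^*\kappa\cap[\PP]^{\vir}$ satisfies
\begin{equation}\label{eq:eta}
\bigl\langle g^*(h_u^{d_u-k}z^{r-1}),\eta\bigr\rangle\neq0 .
\end{equation}

Put $E=A$ if $x_u>0$. If $x_u=0$, the objects parametrized by $U$ are stable, and we let $E$ be a stable object of class $a^*$. In both cases $V(\cG,E)$ is a vector bundle on $U$, of rank $(u,[E])$. This rank is less than $n=(b,[E])$, so $c_n(V(\cB,E))=0$. Up to sign, this Chern class is a monic polynomial of degree $n$ in $z$ over $\bA_b$.

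Divide $h_u^{d_u-k}z^{r-1}$ by this polynomial, and use \eqref{eq:eta}. We find $i<n$ such that the image $y\in H_*(M^\circ(b))$ of $g^*z^i\cap\eta$ pairs nontrivially with $\bA_b$. Lemma~\ref{lem:diag}(2) gives a nonzero $R\in\bA$ representing $y+\tau_*y$. Since $d_b=d_u+2r+a^2$, we have
\[
\deg R=2(r+a^2+1+k+i)\leq5N|u| .
\]

\emph{Step 5: the contradiction.} Let $2j-1\leq\epsilon|u|$ and put $q=2k+2j-1$. By \eqref{eq:killed}, the class $\psi_j(\gamma)\kappa\in H^q_c(U)$ maps to zero in $H^q(\tM)$. So it comes from $H^{q-1}(W)$, and it has weight less than $q$.

Let $\psi\in\bA_b$ be a normalized odd generator of degree at most $\epsilon|u|$. Then $g^*\psi$ is a combination of these $\psi_j(\gamma)$ whose coefficients are algebraic classes. So the Poincar\'e dual of $\psi\cap y$ is a sum of images of the classes $\psi_j(\gamma)\kappa$ under morphisms of mixed Hodge structures
\[
H^q_c(U)\longrightarrow H^{q+2m}(M^\circ(b))(m).
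\]
The target has weights at least $q$, because $M^\circ(b)$ is smooth. So these images vanish. Hence $\psi R$ vanishes on $\cM^\circ(b)$.

By \eqref{eq:long}, we have $\deg(\psi R)+1\leq6N|u|\leq c_1\rho(b)$. Thus $\psi R=0$ in $\bA$ by Proposition~\ref{prop:free}. It follows that $R$ is divisible by the product of all normalized odd generators of degree at most $\epsilon|u|$. The degree of this product grows quadratically in $|u|$, while $N$ is bounded. This is a contradiction.
\end{proof}

\subsection{Components of direct sums}
Proposition~\ref{prop:cusp} gives no information on short classes. The next statement will be enough to handle them.

\begin{proposition}\label{prop:null}
Let $\cY$ be a connected component of $\cM(w)$ that consists of stable objects, and let $0\neq\gamma\in H^3(X)$. Let $\cY_n$ be the connected component of $\cM(nw)$ containing the image of $\cY^n$. For all large even $n$, the class $\psi_1(\gamma)$ is nonzero on $\cY_n$.
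\end{proposition}

\begin{proof}
Suppose that it vanishes. Let $\psi$ be an odd generator of degree at most $c_1n/3$, not proportional to $\psi_1(\gamma)$. Apply Lemma~\ref{lem:division} to the characteristic function $\mathbf 1$ of $\cY_n$. This gives $\psi\mathbf 1=q\psi$ with $q\in\QQ$. Multiplying by $\psi_1(\gamma)$ shows that $q=0$. So all odd generators of degree at most $c_1n/3$ vanish on $\cY_n$.

Put $a^*=w_0$, and complete it to a basis $(a,a^*)$ as in \S\ref{ss:hecke} with $a$ odd and $(a,a^*)>0$. The class $b=nw+a$ is primitive and odd, so $M(b)$ is smooth and projective. Let $T=\PP\Hom(\cB,A)$, where $\cB$ is the universal family on $M(b)$. Since $\Ext^2(B,A)=0$, every component of $T$ has dimension at least $d_b-(a,b)-1$. By Lemma~\ref{lem:hecke}(1), taking kernels defines a map $T\to\cM(nw)$.

Choose pairwise nonisomorphic $G_1,\dots,G_n\in\cY$. Each $\Ext^1(A,G_i)$ is nonzero, so Lemma~\ref{lem:hecke}(4) gives a point $(B\to A)$ of $T$ with kernel $\bigoplus G_i$. Let $T'$ be an irreducible component of $T$ through this point, and let $Z\subset M(b)$ be its image. As $\cY$ is bounded,
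\[
\dim\Hom(B,A)\leq1+\sum_i\dim\Hom(G_i,A)=O(n).
\]
So $Z$ has codimension $O(n)$.

The class $[Z]+[\tau Z]$ is nonzero. By Lemma~\ref{lem:diag}(1), it comes from some $R\in\bA_b$ of degree $O(n)$. On $T'$, the odd classes of $\cB$ are those of the kernel, which lies in $\cY_n$. Therefore $\psi R$ vanishes on $M(b)$ for every normalized odd generator $\psi$ of degree at most $c_1n/3$. Since $\rho(b)=|b|^{4/3}$, Proposition~\ref{prop:free} shows that $R$ is divisible by all these generators. Their product has degree of order $n^2$, a contradiction.
\end{proof}

\subsection{Arbitrary classes}

\begin{theorem}\label{thm:general}
There is $c_2$ such that $\bA^k\to H^k(\cM^\circ(v))$ is bijective for $k+1\leq c_2|v|$.
\end{theorem}

\begin{proof}
Only surjectivity remains. Let $I$ be an octant containing $v$, and let $\alpha\in H^k(\cM_I(v))$. Fix $\gamma\neq0$, and let $\psi=\psi_j(\gamma)$ have degree $k+1$ or $k+2$. By Lemma~\ref{lem:division} we may assume $\psi\alpha=0$. Suppose that $\alpha\neq0$.

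Choose a decomposition $v=u_1+\dots+u_s$ in $I$, with $s$ maximal, such that $\alpha$ is nonzero on $\prod\cM_I(u_i)$. By the K\"unneth formula and maximality, this pullback lies in the tensor product of the cuspidal ideals. Pick connected components $\cY^{(i)}\subset\cM_I(u_i)$ and degrees $k_i$, with $\sum k_i=k$, for which its component in $\bigotimes H^{k_i}(\cY^{(i)})$ is nonzero. Proposition~\ref{prop:cusp} gives $|u_i|\leq r_0+k_i/\epsilon$. So for small $c_2$, the $u_i$ with $k_i>0$ have total length at most $|v|/2$.

If $k_i=0$, then $|u_i|\leq r_0$, and $\cY^{(i)}$ contains no nontrivial direct sum. An extension degenerates to a direct sum, so $\cY^{(i)}$ consists of stable objects. There are finitely many such components, and we fix an even $n$ for which Proposition~\ref{prop:null} applies to all of them. For large $|v|$, one of them, say $\cY$ of class $w$, occurs more than $n$ times. Hence $\alpha$ has nonzero restriction $\alpha_0$ to $\{G\}\times\cM_I(v-nw)$ for some $G\in\cY_n$.

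Choose a loop in $\cY_n$ through $G$ on which $t=\psi_1(\gamma)$ is nonzero. Twist it by the universal line bundle on $B\mathbb G_m$, of class $\zeta$, and consider the direct sum map
\[
S^1\times B\mathbb G_m\times\cM_I(v-nw)\longrightarrow\cM_I(v).
\]
The class $\psi$ pulls back to $\psi+t\zeta^{j-1}/(j-1)!$. Since $k<2j-1$, the pullback of $\alpha$ has no term containing $t\zeta^{j-1}$. So the coefficient of $t\zeta^{j-1}$ in $\psi\alpha$ is $\alpha_0/(j-1)!\neq0$. This contradicts $\psi\alpha=0$.
\end{proof}

\section{Arbitrary threefolds and the Abel--Jacobi map}

\subsection{Deformation to arbitrary $X$}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The moduli stack of GM threefolds is irreducible. It is covered by smooth irreducible affine charts over which the $M(v)$ form a proper family with a relative class $h$ \cite[Theorems~21.24, 21.25 and Corollary~26.2]{BLMNPS}. By Lemma~\ref{lem:ample}, $h$ is relatively ample.

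Given two points of a chart, choose a relative complete intersection that is a linear section of dimension $\lfloor|v|/5\rfloor$ in both fibres. Over a Zariski open set containing the two points, it is smooth and projective and lies in the relative locus $M^\circ(v)$. Parallel transport identifies the cohomology of the two linear sections, compatibly with the tautological classes. By \eqref{eq:lef}, Theorem~\ref{thm:general} therefore holds for every $X$, with a single constant. Now apply \eqref{eq:depth}.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $v=me$ with $e^2=1$ and $m\geq2$, and let $A$ be stable of class $e$. On the stable locus, $V(A,\cE)$ is a vector bundle of rank $m$. The polynomial expressing its Chern class $c_{m+1}$ is a nonzero element of $\bA_v$, and it vanishes on $M^{\st}(v)$. So the conclusion of Theorem~\ref{thm:main} fails in degree $2|v|+2$.
\end{remark}

\subsection{The Abel--Jacobi fibres}

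\begin{proof}[Proof of Theorem~\ref{thm:AJ}]
Let $|v|$ be large. The stack $\cM(v)$ is normal by Lemma~\ref{lem:codim} and connected by Theorem~\ref{thm:main}. So $M(v)$ is integral and normal, and it is projective by Lemma~\ref{lem:ample}. The Abel--Jacobi map of $\tM$ is constant on S-equivalence classes, so it descends to $M(v)$. Write $J=J(X)$.

\emph{Step 1: the critical locus.} Let $0\neq\xi\in H^1(X,\Omega_X^2)=H^0(J,\Omega_J)$. Let $Z$ be a component, of codimension $q$, of the zero locus of $\AJ^*\xi$ in $M^\circ(v)$. We claim that $q\geq c_3|v|$. We may assume that $Z$ meets a linear section $Y$ of dimension $\lfloor|v|/5\rfloor$.

Let $S$ be a smooth projective alteration of a component of $Z\cap Y$ that carries a family $\cE$. Write its Atiyah class as $\at_X+\at_S$. By Serre duality,
\[
\xi\at_X\in\Ext^2(\cE,\cE\otimes\omega_X)=H^0(S,\Omega_{M^\circ(v)}|_S).
\]
The differential of $\AJ$ is the semiregularity map \cite{BF}. So this section is $\pm\AJ^*\xi$, and it vanishes. By cyclicity of the trace,
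\[
\psi_j(\xi)=\pm\frac1{j!}\,p_*\operatorname{tr}\bigl(\xi\at_X\at_S^{\,j}\bigr)=0\quad\text{in }H^{j-1}(S,\Omega^j_S)
\]
for all $j$. Hence the class of this component, which is nonzero in $H^{2q}(Y,\mathbb C)$, is annihilated by a normalized odd generator of degree $2q+1$. By Theorem~\ref{thm:main} and \eqref{eq:lef}, this is impossible if $q/|v|$ is small. The claim follows.

Letting $[\xi]$ vary in $\PP^9$, we find that $\AJ$ is smooth on an open set $M'\subset M^\circ(v)$ whose complement has codimension at least $c_4|v|$, both in $M(v)$ and in the stack. Each component of a fibre of $\cM(v)\to J$ has codimension at most $10$, so it meets this open set. Thus the fibres are local complete intersections of codimension $10$ and are regular in codimension one. So they are normal, and the map is flat. Both properties pass to good moduli spaces. Being flat and proper, $M(v)\to J$ is surjective.

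From now on, linear sections have dimension $\lfloor c_4|v|/2\rfloor$, so they lie in $M'$. We take $k\leq c|v|-1$ with $c$ small.

\emph{Step 2: twisted cohomology.} Let $\varrho\neq1$ be a character of finite order of $\pi_1(J)=H_3(X,\ZZ)$. Through $c_2$, it defines a local system on the base of any family, compatibly with direct sums. We claim that $H^k(Y,\varrho)=0$. By the deformation argument above, we may check this for very general $X$.

Choose $e$ with $e^2=1$ and a sector $I$ containing $e$ and $v-e$. Suppose $0\neq\alpha\in H^k(Y,\varrho)$. Hard Lefschetz gives $\alpha'\in H^k(Y,\varrho^{-1})$ with $\alpha\alpha'\neq0$. Both classes extend to $\cM_I(v)$, and their product is given by a nonzero $R\in\bA^{2k}$. By Lemma~\ref{lem:H1}, there is a loop in $M(e)$ on which $\varrho$ is nontrivial. The twisted cohomology of $S^1\times\cM(v-e)$ then vanishes. So $R$ vanishes on $\cM(v-e)$, contradicting Theorem~\ref{thm:main}.

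\emph{Step 3: the fibres.} Fix $p\in J$ and choose $Y$ general. Then $Y\to J$ is smooth near $p$, and $H^k(M'_{p'})\cong H^k(Y_{p'})$ both for $p'=p$ and for general $p'$. So the local system $p'\mapsto H^k(M'_{p'})$, defined over a dense open subset of $J$, extends across $p$. Since $p$ is arbitrary, its monodromy factors through $\pi_1(J)$. Abelian monodromy of a smooth projective family is finite \cite[\S4.2]{Del}.

Let $Y'\to Y$ be the pullback of an isogeny that kills this monodromy. By the invariant cycle theorem \cite[4.1.1]{Del}, the map $H^k(Y')\to H^k(Y_p)$ is surjective. By Step~2, $H^k(Y')=H^k(Y)=\bA_v^k$. So $\bA_v^k$ surjects onto $H^k(Y_p)$.

The classes $\psi_1(\gamma)$ come from $J$, so they vanish on $Y_p$. Conversely, suppose that $P\in\bA_v^k$ vanishes on $Y_p$. The class $[Y_p]$ is a nonzero multiple of the product of the twenty generators $\psi_1$. So $P$ annihilates this product, and by Theorem~\ref{thm:main} it lies in the ideal that they generate.

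Finally, $M^{\st}(v)_p$ is a local complete intersection, so $H^k(M^{\st}(v)_p)=H^k(M'_p)$ as in \eqref{eq:depth}. This proves (2). For $k=0$, it shows that the dense open subset $M^{\st}(v)_p$ of the normal scheme $M(v)_p$ is connected. So $M(v)_p$ is integral, which completes the proof of (1).
\end{proof}

\begin{thebibliography}{BLMNPS}
\small

\bibitem[AB]{AB} M.~Atiyah and R.~Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London A \textbf{308} (1983), 523--615.

\bibitem[BF]{BF} R.-O.~Buchweitz and H.~Flenner, \emph{A semiregularity map for modules and applications to deformations}, Compos. Math. \textbf{137} (2003), 135--210.

\bibitem[BLMNPS]{BLMNPS} A.~Bayer, M.~Lahoz, E.~Macr\`i, H.~Nuer, A.~Perry and P.~Stellari, \emph{Stability conditions in families}, Publ. Math. IH\'ES \textbf{133} (2021), 157--325.

\bibitem[BLMS]{BLMS} A.~Bayer, M.~Lahoz, E.~Macr\`i and P.~Stellari, \emph{Stability conditions on Kuznetsov components}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{56} (2023), 517--570.

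\bibitem[BM]{BM} A.~Bayer and E.~Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. \textbf{27} (2014), 707--752.

\bibitem[CB]{CB} W.~Crawley-Boevey, \emph{Normality of Marsden--Weinstein reductions for representations of quivers}, Math. Ann. \textbf{325} (2003), 55--79.

\bibitem[CW]{CW} I.~Coskun and M.~Woolf, \emph{The stable cohomology of moduli spaces of sheaves on surfaces}, J. Differential Geom. \textbf{121} (2022), 291--340.

\bibitem[Del]{Del} P.~Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57; \textbf{44} (1974), 5--77.

\bibitem[DIM]{DIM} O.~Debarre, A.~Iliev and L.~Manivel, \emph{On the period map for prime Fano threefolds of degree 10}, J. Algebraic Geom. \textbf{21} (2012), 21--59.

\bibitem[ER]{ER} D.~Edidin and D.~Rydh, \emph{Canonical reduction of stabilizers for Artin stacks with good moduli spaces}, Duke Math. J. \textbf{170} (2021), 827--880.

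\bibitem[FGLZ]{FGLZ} S.~Feyzbakhsh, H.~Guo, Z.~Liu and S.~Zhang, \emph{Lagrangian families of Bridgeland moduli spaces from Gushel--Mukai fourfolds}, Compos. Math. \textbf{161} (2025), 2091--2135.

\bibitem[GM]{GM} M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[G\"ot]{Got} L.~G\"ottsche, \emph{The Betti numbers of the Hilbert scheme of points on a smooth projective surface}, Math. Ann. \textbf{286} (1990), 193--207.

\bibitem[JLLZ]{JLLZ} A.~Jacovskis, X.~Lin, Z.~Liu and S.~Zhang, \emph{Categorical Torelli theorems for Gushel--Mukai threefolds}, arXiv:2108.02946.

\bibitem[KLS]{KLS} D.~Kaledin, M.~Lehn and C.~Sorger, \emph{Singular symplectic moduli spaces}, Invent. Math. \textbf{164} (2006), 591--614.

\bibitem[KP]{KP} A.~Kuznetsov and A.~Perry, \emph{Derived categories of Gushel--Mukai varieties}, Compos. Math. \textbf{154} (2018), 1362--1406.

\bibitem[LLPZ]{LLPZ} C.~Li, Y.~Lin, L.~Pertusi and X.~Zhao, \emph{Higher-dimensional moduli spaces on Kuznetsov components of Fano threefolds}, J. Reine Angew. Math. \textbf{832} (2026), 81--151.

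\bibitem[Ma]{Ma} S.~Ma, \emph{A note on geometry of Bridgeland moduli spaces on Gushel--Mukai threefolds}, arXiv preprint, August 2026.

\bibitem[Mar]{Mar} E.~Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. \textbf{544} (2002), 61--82.

\bibitem[MY]{MY} Y.~Mizuno and T.~Yoshida, \emph{Projectivity of Bridgeland moduli spaces}, arXiv:2612.36353.

\bibitem[MZ]{MZ} A.~Marian and X.~Zhao, \emph{On the group of zero-cycles of holomorphic symplectic varieties}, \'Epijournal G\'eom. Alg\'ebrique \textbf{4} (2020).

\bibitem[PPZ22]{PPZ22} A.~Perry, L.~Pertusi and X.~Zhao, \emph{Stability conditions and moduli spaces for Kuznetsov components of Gushel--Mukai varieties}, Geom. Topol. \textbf{26} (2022), 3055--3121.

\bibitem[PPZ23]{PPZ23} A.~Perry, L.~Pertusi and X.~Zhao, \emph{Moduli spaces of stable objects in Enriques categories}, arXiv:2305.10702.

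\bibitem[PR]{PR} L.~Pertusi and E.~Robinett, \emph{Stability conditions on Kuznetsov components of Gushel--Mukai threefolds and Serre functor}, arXiv:2112.04769.

\bibitem[Sac]{Sac} G.~Sacc\`a, \emph{Moduli spaces on Kuznetsov components are irreducible symplectic varieties}, arXiv:2304.02609.

\end{thebibliography}

\end{document}
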